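\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\nm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Bounded solutions to critical SQG]{Bounded solutions to the critical SQG equation: behavior at infinity, global existence, and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the unforced critical SQG equation in the plane has a global solution, smooth for positive time, for every bounded initial temperature. No decay or symmetry is assumed. For uniformly continuous data the solution is unique up to a change of reference frame. For general bounded data it is not: we give a compactly supported datum, discontinuous at one point, that has a continuum of Leray--Hopf solutions, all smooth for positive time. Our starting point is Kelliher's renormalized Biot--Savart law for the 2D Euler equations.
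\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent The surface quasi-geostrophic (SQG) equation with critical dissipation and no forcing reads
\begin{equation}\label{SQG}
\left\{\begin{array}{l}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\\
u=R^\perp\theta:=\nabla^\perp\Lambda^{-1}\theta,\\
\theta(0)=\theta^0.
\end{array}\right.
\end{equation}
The scalar $\theta$ is the temperature, $\Lambda=(-\Delta)^{1/2}$, and $\nabla^\perp=(-\partial_2,\partial_1)$. We work in the whole plane.

The supremum norm of $\theta$ obeys a maximum principle and is unchanged by the scaling $\theta\mapsto\theta(\lambda t,\lambda x)$. This makes $L^\infty(\R^2)$ the natural space for the data. Despite the global regularity theorems of Kiselev, Nazarov, and Volberg \cite{KNV} and of Caffarelli and Vasseur \cite{CV}, both halves of well-posedness in this space have, to our knowledge, remained open.

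The obstacle to existence is that $R^\perp$ is convolution with a kernel, $K$, of size $|x|^{-2}$, so the integral defining $u$ diverges. Uniqueness has been open even for compactly supported bounded data. Resnick's Leray--Hopf solutions \cite{Re} become smooth at once by \cite{CV}, but this does not show that they are determined by $\theta^0$. We answer the first question positively and the second negatively.

For existence we use an idea of Kelliher \cite{K}, who considered Serfati's solutions \cite{Se} to the 2D Euler equations. He showed that the Biot--Savart law, though it fails for $u(t)$, holds in a renormalized sense for the difference $u(t)-u(0)$. It does so up to a vector, $U_\infty(t)$, that an accelerated frame removes. The reason is that the equation of motion supplies extra decay to the far part of the kernel.

A straight front shows what to expect for SQG. The pair
\[
\theta=\frac2\pi\arctan\frac{x_2}t,\qquad u=\Big(\frac1\pi\log(x_2^2+t^2),\,0\Big)
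\]
has $\theta^0=\operatorname{sgn}x_2$. The truncated integrals $(a_RK)*\theta$, where $a_R$ cuts off at distance $R$, diverge like $\log R$. The divergent part, however, is independent of both $x$ and $t$. We prove that this is always so:
\begin{equation}\label{law}
u(t)-u(0)=U_\infty(t)+\lim_{R\to\infty}(a_RK)*(\theta(t)-\theta^0).
\end{equation}
A single Galilean transformation therefore removes the divergence for all time, and global existence follows.

For the Euler equations, changes of frame are the only source of non-uniqueness \cite{K}. We prove the same for SQG when $\theta^0$ is uniformly continuous. But among the bounded, non-decaying solutions is the one with datum
\begin{equation}\label{datum}
\Theta^0(x)=A\cos(\beta\log|x|),
\end{equation}
which is invariant under dilation by $e^{2\pi/\beta}$. For large $\beta$ it looks, near $|x|=\beta t$, like a sinusoidal shear flow. Such flows are unstable, and when $A\gg\beta$ the instability should spread outward faster than dissipation erases the rings. We make this rigorous by computing the traces of powers of the linearized period map as $\beta\to\infty$. The result is a perturbation that grows from zero at $t=0$, and it survives when \eqref{datum} is cut off.

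\bigskip

We turn to earlier work. The closest is that of Albritton and Bradshaw \cite{AB}. They construct large, non-decaying, self-similar solutions to \eqref{SQG}, imposing rotational symmetry to fix the velocity. They prove uniqueness for small data and suggest that large data may lose it by symmetry breaking. We need no symmetry for existence, and we confirm their suggestion, with discrete in place of continuous self-similarity.

Lazar \cite{La} obtained global weak solutions for bounded data satisfying an additional oscillation condition. A Serfati identity for SQG was introduced by Ambrose, Cozzi, Erickson, and Kelliher \cite{ACEK}, and the subcritical and inviscid equations without decay are treated in \cite{AACK1,AACK2}. In those works the velocity is bounded or uniformly locally square integrable, which excludes the front above. Well-posedness of \eqref{SQG} is known in critical spaces such as $H^1$ \cite{DD} and $\dot B^0_{\infty,1}$ \cite{AH}, and uniqueness for generic rougher data is the subject of \cite{Gen}.

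Non-uniqueness for SQG is known for solutions of negative regularity \cite{BSV}, and in the presence of a force \cite{CFMS,MeS}. The passage from self-similar instability to non-uniqueness is due to Jia and \v Sver\'ak \cite{JS} and to Vishik \cite{Vi}; see also \cite{ABC} and the computer-assisted work \cite{HWY}. For the unforced 2D Euler equations with unbounded vorticity, see the recent preprints \cite{Ch,Co,HQSZ}.

The instability of sinusoidal shear goes back to Meshalkin and Sinai \cite{MS}, and for SQG to Friedlander and Shvydkoy \cite{FS}. That local absolute instability produces a global mode is a familiar physical principle \cite{HM}. Our trace limit is of the type introduced by Kac, Murdock, and Szeg\H o \cite{KMS}, and our nonlinear step follows Grenier's method of high-order approximate solutions \cite{Gr}.

\bigskip

Section \ref{S2} states the results and Section \ref{S3} collects preliminaries. We prove \eqref{law} in Section \ref{S4}, and existence and uniqueness in Section \ref{S5}. Section \ref{S6} establishes the instability, which Section \ref{S7} converts into non-uniqueness. Section \ref{S8} has closing comments, and two general lemmas are left to the appendix.

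\section{Statement of results}\label{S2}

\noindent The kernel of $R^\perp$ is $K(x)=-x^\perp/(2\pi|x|^3)$, taken as a principal value. Fix a smooth radial function $0\le a\le1$, equal to $1$ on $B_1$ and supported in $B_2$. Set $a_R=a(\cdot/R)$ and $F=(1-a)K$. For $f\in L^\infty$ let
\[
\F[f](x)=\int\big(F(x-y)-F(-y)\big)f(y)\,dy,\qquad \U[f]=(aK)*f+\F[f].
\]
The Riesz transform of a bounded function is defined modulo constants, and $\U[f]$ is one representative of it.

\begin{definition}\label{sol}
A \emph{bounded solution} is a pair $(\theta,u)$ such that
\begin{enumerate}[(a)]
\item $\theta\in C([0,\infty);L^2_{loc})$, and $\sup_{t>0}t^k\nm{\nabla^k\theta(t)}_\infty<\infty$ for each $k\ge0$;
\item $u(t)=\U[\theta(t)]+c(t)$ for some continuous $c\colon[0,\infty)\to\R^2$;
\item $\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0$ for $t>0$.
\end{enumerate}
We write $\theta^0=\theta(0)$ and $u^0=u(0)$.
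\end{definition}

\begin{definition}
The \emph{change of frame} along $X\in C^1([0,\infty);\R^2)$ is
\begin{equation}\label{frame}
\bar\theta(t,x)=\theta(t,x+X(t)),\qquad\bar u(t,x)=u(t,x+X(t))-X'(t).
\end{equation}
\end{definition}

\begin{theorem}[Characterization]\label{T1}
To each bounded solution corresponds a continuous $U_\infty\colon[0,\infty)\to\R^2$, with $U_\infty(0)=0$, for which the following hold.

\noindent(i) Serfati identity:
\[
u(t)-u^0=U_\infty(t)+(aK)*(\theta(t)-\theta^0)-\int_0^t\big[\partial_iF*(u^i\theta)+(\Lambda F)*\theta\big]\,ds.
\]
(ii) The renormalized law \eqref{law}, with convergence in $L^2_{loc}$.

\noindent(iii) A change of frame with $X(0)=0$ gives a bounded solution, and replaces $U_\infty$ by $U_\infty-X'+X'(0)$.
\end{theorem}

We call a solution \emph{inertial} if $U_\infty\equiv0$. By (iii), every bounded solution is inertial in a suitable frame.

\begin{theorem}[Existence and uniqueness]\label{T2}
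Let $\theta^0\in L^\infty(\R^2)$ and $c^0\in\R^2$. There is an inertial bounded solution with data $\theta^0$ and $u^0=\U[\theta^0]+c^0$. It satisfies $\nm{\theta(t)}_\infty\le\nm{\theta^0}_\infty$ and
\begin{equation}\label{smooth}
\nm{\nabla^k\theta(t)}_\infty\le C(k,\nm{\theta^0}_\infty)\,t^{-k},\qquad k\ge0,\ t>0.
\end{equation}
If $\theta^0$ is uniformly continuous, it is the only inertial bounded solution with these data, and every bounded solution with initial temperature $\theta^0$ arises from it by a change of frame.
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{T3}
There are $A,\beta>0$ such that
\[
\theta^0(x)=A\,a(x)\cos(\beta\log|x|)
\]
is the initial temperature of a family $(\theta_z)_{z\in\mathbb C}$ of distinct inertial bounded solutions. Each lies in $C([0,\infty);L^2)$, has velocity $R^\perp\theta_z$, and satisfies
\begin{equation}\label{energy}
\nm{\theta_z(t)}_2^2+2\int_0^t\nm{\Lambda^{1/2}\theta_z}_2^2\,ds=\nm{\theta^0}_2^2,\qquad t\ge0.
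\end{equation}
For $z\ne0$ the solution $\theta_z$ is not radial.
\end{theorem}

In particular, Leray--Hopf solutions of the unforced equation \eqref{SQG} are not unique. By Theorem \ref{T1}(iii), no two of the $\theta_z$ differ by a change of frame.

\section{Background material}\label{S3}

\noindent Let $\langle x\rangle=(1+|x|^2)^{1/2}$, $\rho=\langle x\rangle^{-3}$, and $\nm f_\rho^2=\int\rho|f|^2$. We write $\Pi_t$ for the Poisson kernel, so that $e^{-t\Lambda}f=\Pi_t*f$ and $\rho=2\pi\Pi_1$.

\begin{prop}\label{PU}
For $f\in L^\infty$,
\begin{gather}
(a_RK)*f-\big((a_RF)*f\big)(0)\to\U[f]\quad\text{in }L^2_{loc},\label{trunc}\\
\nm{\nabla\F[f]}_\infty+\nm{\U[f]}_{BMO}\le C\nm f_\infty,\qquad\nm{\U[f]}_\rho\le C\nm f_\rho.\label{Ubound}
\end{gather}
Also, $\nm{\nabla\U[f]}_{C^{k,\delta}}\le C\nm f_{C^{k+1,\delta}}$ for $k\ge0$ and $0<\delta<1$.
\end{prop}

\begin{proof}
Since $|\nabla(a_RF)|+|\nabla F|\le C\rho$, we obtain \eqref{trunc} by dominated convergence, as well as the bound on $\nabla\F[f]$. The $BMO$ and H\"older bounds are classical. For dyadic $R\ge1$ and $x\in B_R$, write $\U[f](x)$ as
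\[
K*(f1_{B_{4R}})(x)-\int_{B_{4R}}F(-y)f(y)\,dy+\int_{|y|>4R}\big(F(x-y)-F(-y)\big)f(y)\,dy.
\]
Put $f_R=R^{-3/2}\nm f_{L^2(B_R)}$, so that $\nm f_\rho^2\simeq\sum_Rf_R^2$. Use the $L^2$-boundedness of $R^\perp$ on the first term, and Cauchy--Schwarz on dyadic annuli for the others. This gives
\[
(\U[f])_R\le C\sum_{R'}\min(R/R',R'/R)^{1/2}f_{R'},
\]
and Young's inequality finishes the proof.
\end{proof}

The field $\U[f]$ is divergence-free, and $\U[1]=0$. Modulo constants, $\U$ commutes with translations, dilations, and $e^{-t\Lambda}$. If $f$ is radial, the constant in \eqref{trunc} vanishes and $\U[f]=\Omega x^\perp$ with $\Omega$ radial. For smooth radial $f$,
\begin{equation}\label{Omega}
\Omega(x)=\int_0^1s\,(\curl\U[f])(sx)\,ds.
\end{equation}

The change of frame \eqref{frame} preserves the equation for $\theta$ and replaces $c$ by $c+\F[\theta](X)-X'$. Since $\F[\theta]$ is continuous and uniformly Lipschitz in $x$, we can choose $X$ to make this vanish, with $X$ prescribed at any one time. We call a solution with $c\equiv0$ \emph{pinned}.

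Suppose $f$ is bounded, along with its spatial derivatives, and solves $\partial_tf+u\cdot\nabla f+\Lambda f=g$. We have $2f\Lambda f\ge\Lambda(f^2)$ by \cite{CC}, $|\Lambda\rho|\le2\rho$, and $|\nabla\rho|\le3\rho/\langle x\rangle$. Hence
\begin{equation}\label{wen}
\frac d{dt}\nm f_\rho^2\le\int\Big(2+\frac{3|u|}{\langle x\rangle}\Big)\rho f^2+2\nm f_\rho\nm g_\rho.
\end{equation}
For a pinned bounded solution, $|\theta(t,x)-\theta(t,y)|\le C\min(1,|x-y|/t)$ gives
\begin{equation}\label{pin}
|u(t,x)|\le C\langle x\rangle\log(2+1/t).
\end{equation}

We use three results from the literature.
\begin{enumerate}[(A)]
\item \cite{CV,DD} For $\theta^0\in H^\infty=\bigcap_sH^s$, \eqref{SQG} has a global solution in $C^1([0,\infty);H^\infty)$, and its supremum norm is nonincreasing.
\item \cite{CV} Let $f$ be a classical solution to $\partial_tf+v\cdot\nabla f+\Lambda f=0$ on $[\frac12,1]\times\R^2$ with $\dv v=0$. Suppose $\nm f_\infty+\nm v_{BMO}+\nm v_{L^2(B_1)}\le m_0$ at all times. Then $\nm{f(1)}_{C^\delta(B_{1/2})}\le C$, where $\delta\in(0,1)$ and $C$ depend only on $m_0$.
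\item \cite{Si} Suppose instead that the equation has right-hand side $g$, and that $\nm f_\infty+\nm v_{C^\delta(B_1)}+\nm g_{C^\delta(B_1)}\le m_0$ at all times. Then $\nm{f(1)}_{C^{1,\delta}(B_{1/2})}\le C(m_0,\delta)$.
\end{enumerate}

\begin{prop}\label{Pdecay}
The solutions in (A) are inertial bounded solutions and satisfy \eqref{smooth}.
\end{prop}

\begin{proof}
By scaling it suffices to prove \eqref{smooth} at $t=1$, near an arbitrary point $x_0$. Pin the solution with $X(1)=x_0$. By \eqref{Ubound}, (B) applies with $m_0=C\nm{\theta^0}_\infty$ and gives a $C^\delta$ bound. A $C^{k,\delta}$ bound at $t=1$ gives one on $[\frac12,1]$ by scaling. Differentiating the pinned equation $k$ times and using Proposition \ref{PU} and (C), we get a $C^{k+1,\delta}$ bound at $t=1$. This proves \eqref{smooth}. The solution is inertial because $(a_RK)*\theta\to R^\perp\theta$ for $\theta\in L^2$.
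\end{proof}

\section{Characterization of the velocity}\label{S4}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Write $F$ as the sum of $(a_{2R}-a_R)K$ over dyadic $R\ge1$. By scaling, $\Lambda$ of the general term has $L^1$ norm $C/R$, so $\Lambda F\in L^1$. For $R\ge2$ we have $F-a_RF=R^{-2}F(\cdot/R)$. Thus $\Lambda(a_RF)\to\Lambda F$ in $L^1$.

Testing the equation with $(a_RF)(x-\cdot)$ gives
\[
(a_RF)*(\theta(t)-\theta^0)=-\int_0^t\big[\partial_i(a_RF)*(u^i\theta)+\Lambda(a_RF)*\theta\big]\,ds.
\]
By \eqref{Ubound}, $\nm{u(s)}_\rho$ is locally bounded in time, and $|\nabla(a_RF)|\le C\rho$. The right-hand side therefore converges locally uniformly to
\[
\Phi(t,\cdot)=-\int_0^t\big[\partial_iF*(u^i\theta)+(\Lambda F)*\theta\big]\,ds.
\]
So $(a_RK)*(\theta(t)-\theta^0)$ converges to $(aK)*(\theta(t)-\theta^0)+\Phi(t,\cdot)$. By \eqref{trunc}, the limit also equals $\U[\theta(t)-\theta^0]+\Phi(t,0)$. This proves (i) and (ii) with
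\begin{equation}\label{Uinf}
U_\infty(t)=c(t)-c(0)-\Phi(t,0).
\end{equation}

We saw in Section \ref{S3} that \eqref{frame} gives a solution. By \eqref{trunc},
\[
(a_RK)*(\bar\theta(t)-\theta(t))\to u(t,\cdot+X(t))-u(t).
\]
Adding this to (ii), and noting that $\bar u^0=u^0-X'(0)$, proves (iii).
\end{proof}

\section{Existence and uniqueness}\label{S5}

\noindent The Serfati identity keeps the velocity of an inertial solution from drifting to infinity. This gives compactness.

\begin{prop}\label{Pcompact}
Let $(\theta_n,u_n)$ be inertial bounded solutions that satisfy the bounds in Definition \ref{sol}(a) uniformly in $n$. Suppose $\theta_n^0\to\theta^0$ in $L^2_{loc}$ and $c_n(0)\to c^0$. Then along a subsequence $\theta_n$ converges locally uniformly for $t>0$, and $c_n$ locally uniformly for $t\ge0$. The limit is an inertial bounded solution with data $\theta^0$ and $\U[\theta^0]+c^0$.
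\end{prop}

\begin{proof}
By \eqref{Uinf} and \eqref{Ubound}, $|c_n'|\le C(1+|c_n|)$. So on bounded time intervals $c_n$ is uniformly Lipschitz and $\nm{u_n}_\rho$ is bounded. The equation then bounds $\partial_t\theta_n$ locally for $t>0$, and Arzel\`a--Ascoli gives the convergence. For each $t>0$, $\theta_n(t)$ converges in $\nm\cdot_\rho$, and hence so does $u_n(t)$. The equation and the identity $c(t)-c(0)=\Phi(t,0)$ pass to the limit.

It remains to prove continuity at $t=0$. For $t\le1$ and $\phi\in C_c^\infty$, the equation gives $|\int\phi\,(\theta_n(t)-\theta_n^0)|\le C_\phi t$, while \eqref{wen} gives $\nm{\theta_n(t)}_\rho^2\le\nm{\theta_n^0}_\rho^2+Ct$. Both bounds hold in the limit, and together they imply $\nm{\theta(t)-\theta^0}_\rho\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
\emph{Existence.} Choose $\theta_n^0\in C_c^\infty$, bounded by $\nm{\theta^0}_\infty$ and converging to $\theta^0$ in $L^2_{loc}$. For the solutions of Proposition \ref{Pdecay}, the constants $c_n(0)$ may diverge. Change frame along $X_n(t)=(c_n(0)-c^0)t$. The new solutions are inertial by Theorem \ref{T1}(iii), satisfy \eqref{smooth}, and have initial constant $c^0$. Now apply Proposition \ref{Pcompact}.

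\emph{Uniqueness.} Let $\theta^0$ be uniformly continuous, and take two bounded solutions with this initial temperature. Pin both with $X(0)=0$. By Theorem \ref{T1}(iii), it suffices to show that the pinned solutions agree.

Let $w=\theta_2-\theta_1$ and $v=u_2-u_1=\U[w]$. With the frequency cutoffs $P_N$ and the norm $\nm\cdot_*$ of Lemma \ref{Lcomm},
\[
(\partial_t+u_2\cdot\nabla+\Lambda)P_Nw=-P_Nv\cdot\nabla\theta_1-\dv[P_N,u_2]w-\dv[P_N,\theta_1]v.
\]
That lemma bounds the $\rho$-norm of the right-hand side by
\[
CN^{1/2}\big(\nm{\nabla\theta_1}_\infty+\nm{\nabla u_2}_\infty\big)\nm w_*.
\]
From \eqref{wen}, \eqref{pin}, and Lemma \ref{Lsmall} below,
\[
\nm{w(t)}_*\le\nm{w(t_0)}_*+\int_{t_0}^t\frac{\varepsilon(s)}s\nm{w(s)}_*\,ds,
\]
where $\varepsilon$ is locally bounded and $\varepsilon(s)\to0$ as $s\to0$. Gronwall's inequality gives $\nm{w(t)}_*\le C(t)\,t_0^{-1/4}\nm{w(t_0)}_*$.

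On the other hand, the equation gives $\nm{\partial_tP_N\theta_i}_\rho\le CN$. Hence $\nm{P_Nw(t_0)}_\rho\le C\min(1,Nt_0)$, and so $\nm{w(t_0)}_*\le Ct_0^{1/2}$. Letting $t_0\to0$ shows that $w=0$.
\end{proof}

\begin{lemma}\label{Lsmall}
For a bounded solution with $\theta^0$ uniformly continuous, $t\,(\nm{\nabla\theta(t)}_\infty+\nm{\nabla u(t)}_\infty)\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Given $(t_0,x_0)$, take the solution $\theta(t_0t,x_0+t_0x)$ and pin it with $X(1)=0$. The result, $(\tilde\theta,\tilde u)$, satisfies Definition \ref{sol}(a) with the same bounds as $\theta$. Its initial temperature is $\theta^0(x_1+t_0\,\cdot)$ for some $x_1$.

Let $f=\tilde\theta-\theta^0(x_1)$, so that $\tilde u=\U[f]$. By \eqref{Ubound}, \eqref{wen}, and \eqref{pin},
\[
\nm{f(1)}_\rho+\nm{\tilde u(1)}_\rho\le C\nm{f(0)}_\rho.
\]
This tends to zero with $t_0$, uniformly in $x_0$. The second derivatives of $f(1)$ and $\tilde u(1)$ are uniformly bounded. By interpolation, $\nabla f(1,0)=t_0\nabla\theta(t_0,x_0)$ and $\nabla\tilde u(1,0)=t_0\nabla u(t_0,x_0)$ tend to zero uniformly.
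\end{proof}

\section{An unstable non-decaying solution}\label{S6}

\noindent We now show that the solution with datum \eqref{datum} is linearly unstable. There are three steps.
\begin{enumerate}
\item On one angular mode, the period map is a contraction plus a Hilbert--Schmidt operator. If it has no large eigenvalue, the regularized traces of its powers obey an upper bound.
\item As $\beta\to\infty$ these traces, divided by $\beta$, converge to an integral of the corresponding traces for sinusoidal shear flows.
\item The unstable eigenvalues of those flows are real. This prevents cancellation in the integral, and the upper bound is violated.
\end{enumerate}

The parameters are an integer $m\ge20$ and a number $\kappa\ge1$. We set
\[
\alpha=\frac9{10},\qquad\beta=\frac m\alpha,\qquad\lambda=e^{2\pi/\beta}<2,\qquad A=\frac{\kappa\beta}{2\pi}.
\]

\subsection{The solution and its linearization}

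Let $(r,\varphi)$ be polar coordinates and $e_\varphi=x^\perp/r$. The Hankel transform of order $l\ge0$ takes $r^{-z}$ to $2^{1-z}\Gamma(\frac{l+2-z}2)\Gamma(\frac{l+z}2)^{-1}k^{z-2}$. Using this twice gives the classical formula
\begin{equation}\label{mellin}
\Lambda^{-1}(r^{-z}e^{il\varphi})=\frac{\Gamma(\frac{l+2-z}2)\Gamma(\frac{l-1+z}2)}{2\,\Gamma(\frac{l+z}2)\Gamma(\frac{l+3-z}2)}\,r^{1-z}e^{il\varphi},\qquad1-l<\re z<2.
\end{equation}
Take $l=0$ and apply $\nabla^\perp$. For $x\ne0$, $\U[r^{-z}](x)$ is analytic in $-1<\re z<2$, so the resulting identity extends to $z=-i\beta$:
\[
\U[r^{i\beta}]=\gamma_\beta\,r^{i\beta}e_\varphi,\qquad
\gamma_\beta=-\frac{\Gamma(1+\frac{i\beta}2)\Gamma(\frac{1-i\beta}2)}{\Gamma(-\frac{i\beta}2)\Gamma(\frac{3+i\beta}2)}.
\]
Since $\Gamma(z+\frac12)/\Gamma(z)\sim z^{1/2}$, we have $\gamma_\beta\to i$ as $\beta\to\infty$. Define
\[
Z=\Pi_t*r^{i\beta},\qquad\Theta=A\re Z,\qquad V=\U[\Theta]=A\re\big(\gamma_\beta\,\Pi_t*(r^{i\beta}e_\varphi)\big).
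\]
Because $V\cdot\nabla\Theta=0$, the pair $(\Theta,V)$ is a bounded solution. It is invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. The linearization about it is
\[
\PP w:=\partial_tw+\Lambda w+V\cdot\nabla w+R^\perp w\cdot\nabla\Theta=0.
\]

Let $L^2_l$ be the space of functions $f(r)e^{il\varphi}$ in $L^2$. On $L^2_l$ the equation becomes
\begin{equation}\label{mode}
\partial_tw=-\Lambda w-\frac{il}r(V\cdot e_\varphi)\,w+i(\partial_r\Theta)\,G_lw,\qquad G_l=\frac lr\Lambda^{-1}.
\end{equation}
Here $\nm{G_l}\le1$, since $|G_lw|\le|\nabla\Lambda^{-1}w|$. The last two terms are bounded operators for $t>0$, so \eqref{mode} has a propagator, $S(t,t')$. With $C_*=\sup_tt\nm{\nabla\Theta(t)}_\infty$, it satisfies $\nm{S(t,t')}\le(t/t')^{C_*}$. Dropping the last term of \eqref{mode} gives a propagator $S_0(t,t')$, which is a contraction.

Let $\D w=\lambda w(\lambda\,\cdot)$, a unitary operator. The \emph{period map} is $M_l=\D S(\lambda,1)$ on $L^2_l$.

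\begin{prop}\label{Pinst}
For some $\kappa$ and $m$, the operator $M_m$ has an eigenvalue of modulus greater than $4$.
\end{prop}

\subsection{The period map in logarithmic coordinates}

Identify $L^2_l$ unitarily with $L^2(\R)$ through
\[
y=\beta\log r,\qquad w=(\beta/2\pi)^{1/2}\,r^{-1}f(y)\,e^{il\varphi}.
\]
Then $\D f=f(\cdot+2\pi)$. For $l\ge1$, $G_l$ commutes with dilations and so is a Fourier multiplier in $y$. By \eqref{mellin} with $z=1-i\beta\xi$, its symbol is
\[
\frac l{2\nu}\cdot\frac{\Gamma(\nu+\frac12)\,\Gamma(\bar\nu)}{\Gamma(\nu)\,\Gamma(\bar\nu+\frac12)},\qquad\nu=\frac{l+i\beta\xi}2.
\]
This has modulus $l/(l^2+\beta^2\xi^2)^{1/2}$. For $l=m$ the modulus is $g(\xi)=\alpha/(\alpha^2+\xi^2)^{1/2}$, and the symbol itself tends to $g$ as $m\to\infty$, pointwise and hence in $L^2$.

Write $G=G_m$, $M=M_m$, $Q=\D S_0(\lambda,1)$, and $B=M-Q$. With $t=\lambda^\tau$, $0\le\tau\le1$, equation \eqref{mode} for $l=m$ is
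\begin{equation}\label{tau}
\partial_\tau w=-\frac{2\pi t}\beta\Lambda w-i\kappa p\,w+i\kappa q\,Gw,\qquad
p=\frac{tm}{Ar}V\cdot e_\varphi,\quad q=\frac tA\partial_r\Theta.
\end{equation}
Duhamel's formula gives
\begin{equation}\label{duh}
B=i\kappa\int_0^1\D S_0(\lambda,\lambda^\tau)\,q(\tau)G\,S(\lambda^\tau,1)\,d\tau.
\end{equation}
Lemma \ref{Lcoef} below shows that $|q|\le C\min(r/\beta,\beta/r)$. Hence $\nm{S(\lambda^\tau,1)}\le e^{C\kappa}$ and $\nm{qG}_{HS}^2=(2\pi)^{-1}\nm g_2^2\int q^2dy\le C\beta$. It follows that
\begin{equation}\label{HS}
\nm B_{HS}^2\le\beta e^{C_0\kappa},
\end{equation}
with $C_0$ an absolute constant. In the same way, each $M_l$ is a contraction plus a Hilbert--Schmidt operator. (Negative modes are the conjugates of positive ones, and $G_0=0$.)

The limit problem lives on $\ell^2(\mathbb Z)$. For $|\xi|\le\frac12$ let
\[
(Jf)_j=\frac\alpha2(f_{j-1}-f_{j+1}),\qquad
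(L_\xi f)_j=\Big(1-\frac1{\sqrt{\alpha^2+(\xi+j)^2}}\Big)f_j.
\]
Also let $b(s)=e^{-s}\exp(-e^{-s})$. This function has integral $1$ over $\R$ and maximum $1/e$.

\subsection{Proof of the instability}

Suppose $Q$ is a contraction and $M-Q$ is Hilbert--Schmidt. Expand $M^n=(Q+(M-Q))^n$ into $2^n$ words. We denote by $T_n(Q,M)$ the sum of the traces of those words in which $M-Q$ occurs at least twice.

\begin{proof}[\textbf{Proof of Proposition \ref{Pinst}}]
Suppose the proposition is false. By Lemma \ref{Ldet} and \eqref{HS}, $|T_n(Q,M)|\le n4^n\beta e^{C_0\kappa}$. By Lemma \ref{Ltrace}, as $m\to\infty$ with $n$ and $\kappa$ fixed, $(2\pi/\beta)\,T_n(Q,M)$ converges to
\begin{equation}\label{I}
I_n(\kappa)=\int_\R\int_{-1/2}^{1/2}e^{2\pi in\xi}\,T_n\big(e^{\kappa b(s)J},e^{\kappa b(s)JL_\xi}\big)\,d\xi\,ds.
\end{equation}
Thus $|I_n(\kappa)|\le2\pi n4^ne^{C_0\kappa}$ for all $n\ge2$ and $\kappa\ge1$.

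After increasing $C_0$, Duhamel's formula gives
\[
\nm{e^{\kappa bJL_\xi}-e^{\kappa bJ}}_{HS}^2\le b^2e^{C_0\kappa}.
\]
By Lemma \ref{Lshear}, the only possible eigenvalue of $e^{\kappa bJL_\xi}$ outside the unit disk is the simple eigenvalue $e^{\kappa b\mu(\xi)}$. Applying Lemma \ref{Ldet} to the integrand of \eqref{I}, we conclude that
\begin{equation}\label{contra}
\iint_{\kappa b(s)\mu(\xi)>\log4}\cos(2\pi n\xi)\,e^{n\kappa b(s)\mu(\xi)}\,d\xi\,ds\le Cn4^ne^{C_0\kappa}.
\end{equation}

Let $\gamma=\max_{s,\xi}b(s)\mu(\xi)>0$. The function $\mu$ has finitely many maximizers. By Dirichlet's theorem on simultaneous approximation, we can fix $n>\max(2,2C_0/\gamma)$ so that $\cos(2\pi n\xi)>\frac12$ at all of them. By continuity there is $\eta\in(0,\gamma)$ such that $\cos(2\pi n\xi)>\frac12$ whenever $b(s)\mu(\xi)\ge\gamma-\eta$.

The set where $b\mu>\gamma-\eta/2$ has positive measure. The whole domain of integration in \eqref{contra} has measure at most $C\kappa$, by Chebyshev's inequality. So for large $\kappa$ the left-hand side of \eqref{contra} is at least
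\[
c\,e^{n\kappa(\gamma-\eta/2)}-C\kappa\,e^{n\kappa(\gamma-\eta)},\qquad c>0.
\]
Since $n(\gamma-\eta/2)>C_0$, this contradicts \eqref{contra} as $\kappa\to\infty$.
\end{proof}

It remains to prove the three lemmas of this section that we have used. In the first two, $\kappa$ is fixed and limits are taken as $m\to\infty$. Given $s\in\R$, we define the integer $j=j(s,m)$ by $\lambda^j\le\beta e^s<\lambda^{j+1}$.

\begin{lemma}\label{Lcoef}
We have $|q|\le C\min(r/\beta,\beta/r)$ with $C$ absolute. For each $s$,
\[
q(\tau,y+2\pi j)\to-b(s)\sin y,\qquad p(\tau,y+2\pi j)\to-\alpha b(s)\sin y,
\]
uniformly in $\tau\in[0,1]$ and locally uniformly in $y$.
\end{lemma}

\begin{proof}
Here $1\le t\le2$. First, $|\nabla Z|\le\beta\,\Pi_t*r^{-1}=\beta(r^2+t^2)^{-1/2}\le\beta/r$. Next, $r^{i\beta}=\dv(xr^{i\beta})/(2+i\beta)$. Moving the divergence onto $\Pi_t$ gives $|\nabla Z|+|\nabla^2Z|\le C(1+r)/\beta$. Since $\nabla Z$ vanishes at the origin, $|\nabla Z|\le Cr/\beta$.

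For the limits take $x=(r,0)$ with $r=\lambda^je^{y/\beta}$. Then $r^{i\beta}=e^{iy}$, $\beta/r\to e^{-s}$, and $t\to1$. For fixed $x'$,
\[
|x-x'|^{i\beta}\to e^{iy}\exp(-ie^{-s}x_1'),\qquad e_\varphi(x-x')\to(0,1).
\]
The kernels $\Pi_t$ and $\partial_1\Pi_t$ are bounded by $C\rho$, and $\widehat{\Pi_1}(k)=e^{-|k|}$. Dominated convergence gives
\[
\partial_rZ\to ib(s)e^{iy},\qquad V\cdot e_\varphi/A\to\exp(-e^{-s})\re(ie^{iy}).
\]
Finally, $m/r\to\alpha e^{-s}$.
\end{proof}

\begin{lemma}\label{Ltrace}
For each $n\ge2$, $(2\pi/\beta)\,T_n(Q,M)\to I_n(\kappa)$.
\end{lemma}

\begin{proof}
\emph{Step 1: local limits.} Let $Y$ be an operator on $L^2(\R)$, depending on $m$ and bounded uniformly in $m$. Put $Y_s=\D^jY\D^{-j}$. We say that $Y$ has local limits $Y_s^\infty$ if, for every $s$, both $Y_s\to Y^\infty_s$ and $Y_s^*\to(Y_s^\infty)^*$ strongly. This property is preserved by sums and products.

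By Lemma \ref{Lcoef}, $qG$ has local limits $-b(s)\sin y\;g(-i\partial_y)$. We claim that $S_0(\lambda^\tau,\lambda^{\tau'})$ has local limits
\begin{equation}\label{S0lim}
\exp\big(i(\tau-\tau')\kappa b(s)\alpha\sin y\big).
\end{equation}
Conjugation by $\D^j$ replaces $\Lambda$ by $\lambda^{-j}\Lambda$. For a fixed $f\in C_c^\infty(\R)$, the corresponding $w$ satisfies $\nm{\Lambda w}_2=\nm{\nabla w}_2\le C_f\beta$. So the conjugated dissipative term of \eqref{tau}, applied to $f$, is $O(1/\beta)$. Hence \eqref{S0lim} applied to $f$ solves the conjugated equation for $S_0$ with an error that tends to zero in $L^2$. Since $S_0$ is a contraction, strong convergence follows. The same argument, run backward in time, applies to the adjoint.

Iterating Duhamel's formula expresses $S$ as a series in $S_0$ and $qG$ that converges uniformly in $m$. So $S(\lambda^\tau,1)$ has local limits
\begin{equation}\label{Slim}
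\exp\Big(i\tau\kappa b(s)\alpha\sin y\,\big(1-(\alpha^2-\partial_y^2)^{-1/2}\big)\Big).
\end{equation}
In particular, $Q$, $M$, and $B$ have local limits.

\emph{Step 2: localizing the trace.} Take a word in $Q$ and $B$, and substitute \eqref{duh} for two occurrences of $B$. After a cyclic permutation, its trace is an integral over $(\tau_1,\tau_2)\in[0,1]^2$ of $-\kappa^2\tr(EE')$, where
\[
E=q(\tau_1)GY,\qquad E'=q(\tau_2)GY',
\]
and $Y,Y'$ have local limits. Since $|\tr(EE')|\le C\beta$, it suffices to find the limit for fixed $\tau_1,\tau_2$.

Let $\chi$ be the indicator of $[0,2\pi)$. Each value of $j$ is taken on an $s$-interval of length $2\pi/\beta$. Therefore
\begin{equation}\label{loc}
\frac{2\pi}\beta\tr(EE')=\int_\R\tr\big(\chi E_s\,E'_s\chi\big)\,ds.
\end{equation}
By Lemma \ref{Lcoef} and the $L^2$-convergence of the symbol of $G$, the operator $\chi\,(qG)_s$ converges in Hilbert--Schmidt norm, and that norm is at most $Ce^{-|s|}$. The same holds for $\chi E_s$, because $Y_s^*$ converges strongly. So $\chi E_s\to\chi E_s^\infty$ in $L^2(ds;HS)$.

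For the other factor,
\[
\int_\R\nm{E_s'\chi}_{HS}^2\,ds=\frac{2\pi}\beta\nm{E'}_{HS}^2\le C,
\]
and each matrix entry of $E_s'\chi$ converges boundedly for every $s$. So $E_s'\chi\to E_s'^\infty\chi$ weakly in $L^2(ds;HS)$. Hence \eqref{loc} converges to $\int\tr(\chi E_s^\infty E_s'^\infty\chi)\,ds$.

\emph{Step 3: Bloch decomposition.} The limit operators commute with $\D$. Under the map $f\mapsto(\hat f(\xi+l))_{l\in\mathbb Z}$, $|\xi|\le\frac12$, such an operator $P$ is the direct integral of fibers $P(\xi)$ acting on $\ell^2(\mathbb Z)$. Plancherel's theorem gives $\nm{P\chi}_{HS}^2=\int\nm{P(\xi)}_{HS}^2\,d\xi$. By polarization,
\[
\tr(\chi E_s^\infty E_s'^\infty\chi)=\int_{-1/2}^{1/2}\tr\big(E_s^\infty(\xi)E_s'^\infty(\xi)\big)\,d\xi.
\]
In each fiber we undo the cyclic permutation and the two Duhamel integrals. This recovers the trace of the original word, formed from the fibers of the local limits of $Q$ and $M$. The fibers of $\D$ and of $i\alpha\sin y$ are $e^{2\pi i\xi}$ and $J$. So by \eqref{S0lim} and \eqref{Slim}, the fibers for $Q$ and $M$ are $e^{2\pi i\xi}e^{\kappa bJ}$ and $e^{2\pi i\xi}e^{\kappa bJL_\xi}$. Summing over words gives \eqref{I}.
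\end{proof}

\begin{lemma}\label{Lshear}
The spectrum of $JL_\xi$ in the open right half-plane is either empty or a single algebraically simple, real eigenvalue, $\mu(\xi)$. Put $\mu(\xi)=0$ in the first case. Then $\mu$ is continuous on $[-\frac12,\frac12]$, $\mu(0)>0$, and $\mu$ has finitely many maximizers.
\end{lemma}

\begin{proof}
The operator $JL_\xi$ is a compact perturbation of the bounded skew-adjoint operator $J$. So its spectrum off the imaginary axis consists of isolated eigenvalues of finite multiplicity.

The flow $e^{tJL_\xi}$ conserves the form $\langle L_\xi f,f\rangle$. Letting $t\to-\infty$, we see that this form vanishes on the span of the generalized eigenvectors belonging to the right half-plane. Since $\alpha^2+\frac14>1$, the form is positive definite on $\{f_0=0\}$. The span therefore has dimension at most one. As $JL_\xi$ is real, the eigenvalue is real. For $\xi^2>1-\alpha^2$, and so near $\xi=\pm\frac12$, the form is positive definite and $\mu=0$.

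Perturbation theory for a simple eigenvalue shows that $\{\mu>0\}$ is open and that $\mu$ is analytic there. Upper semicontinuity of the spectrum gives continuity elsewhere. On each component of $\{\mu>0\}$, $\mu$ tends to zero at the endpoints and so is not constant. The maximizers thus cannot accumulate, once we know that $\mu(0)>0$.

The entry of $L_0$ at $j=0$ is $-\frac19$. Let $L_+$ be $L_0$ with this entry replaced by $1$. Then $L_+$ is positive and invertible, $L_+\le1$, and $L_0^{-1}=L_+^{-1}-10\,e_0\otimes e_0$. For $\mu>0$ let
\[
h=\mu(\mu L_+^{-1}-J)^{-1}e_0,
\]
a real vector depending continuously on $\mu$. As $\mu\to\infty$, $h_0\to1$. Pairing the equation for $h$ with $h$ gives $\nm h^2\le\langle L_+^{-1}h,h\rangle=h_0$, so $\nm h\le1$. As $\mu\to0$ we have $Jh=\mu(L_+^{-1}h-e_0)\to0$. Since $J$ is injective, $h\to0$ weakly, and $h_0\to0$.

Hence $h_0=\frac1{10}$ for some $\mu>0$. For this value, $\mu L_0^{-1}h=Jh$, and $L_0^{-1}h$ is an eigenvector of $JL_0$ with eigenvalue $\mu$.
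\end{proof}

\section{Non-uniqueness}\label{S7}

\noindent Fix $\kappa$ and $m$ as in Proposition \ref{Pinst}. Define $\sigma_*$ by letting $\lambda^{\sigma_*}$ be the supremum over $l$ of the spectral radii of the $M_l$. Then $3<\sigma_*\le C_*$. The spectrum of $M_l$ outside the unit disk consists of eigenvalues, and $M_0$ is a contraction. So we can choose $l\ne0$ and an eigenvalue $\zeta$ of $M_l$ with
\[
|\zeta|=\lambda^\sigma,\qquad\sigma>\sigma_*-1>2.
\]
Solve \eqref{mode} on $[1,\lambda]$ starting from an eigenvector, and extend the solution by $\D W(\lambda t)=\zeta W(t)$. Then $\PP W=0$ for all $t>0$. Because $l\ne0$, there is $c_1>0$ such that
\begin{equation}\label{lower}
\nm{\re(zW(\lambda^{-j}))}_2=c_1|z|\lambda^{-j\sigma},\qquad z\in\mathbb C,\ j\in\mathbb Z.
\end{equation}

Let $\theta^0=a\Theta^0$. Its radial solution is $e^{-t\Lambda}\theta^0=\Theta+h$, where $h=e^{-t\Lambda}((a-1)\Theta^0)$. The corresponding velocity is $V+\U[h]=V+\Omega x^\perp$. The function $h$ has bounded spatial derivatives of all orders, uniformly for $t\ge0$. By \eqref{Omega} and Proposition \ref{PU}, so does $\Omega$. The function $\Theta+h+w$ solves \eqref{SQG} exactly when
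\[
\PP w=\N(w):=-\Omega\,\partial_\varphi w-R^\perp w\cdot\nabla h-R^\perp w\cdot\nabla w.
\]

For $\nu\ge\sigma$, let $\E_\nu$ be the set of real $w\in C((0,1];H^\infty)$ that involve only finitely many angular modes and satisfy $\nm{\nabla^kw(t)}_2\le C_kt^{\nu-k}$ for every $k\ge0$. Write $\mathcal If(t)=\int_0^tS(t,t')f(t')\,dt'$.

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Fix $z\in\mathbb C$. Set $w_{-1}=0$, $w_0=\re(zW)$, and $w_{k+1}=w_0+\mathcal I\N(w_k)$. By Lemma \ref{Liter} below and induction, $w_k-w_{k-1}\in\E_{\sigma+k}$. Consequently,
\[
w_k-w_0\in\E_{\sigma+1},\qquad\PP w_k-\N(w_k)=\N(w_{k-1})-\N(w_k)\in\E_{\sigma+k}.
\]
Fix $k>C_*$ and let $\tilde\theta=e^{-t\Lambda}\theta^0+w_k$. On $(0,1]$ this function solves \eqref{SQG} up to an error of $L^2$ norm at most $Ct^{\sigma+k}$. By \eqref{sup} it is bounded, and $\nm{\nabla\tilde\theta(t)}_\infty\le C_*/t+C$.

For $0<\epsilon<1$, let $\theta^\epsilon$ be the solution on $[\epsilon,\infty)$ given by (A) with $\theta^\epsilon(\epsilon)=\tilde\theta(\epsilon)\in H^\infty$. The difference $d=\theta^\epsilon-\tilde\theta$ solves
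\[
\partial_td+R^\perp\theta^\epsilon\cdot\nabla d+\Lambda d=-R^\perp d\cdot\nabla\tilde\theta-\big(\PP w_k-\N(w_k)\big).
\]
The $L^2$ energy estimate gives, uniformly in $\epsilon$,
\[
\nm{d(t)}_2\le C\int_\epsilon^t(t/t')^{C_*}(t')^{\sigma+k}\,dt'\le Ct^{\sigma+k+1},\qquad\epsilon\le t\le1.
\]

As $\epsilon\to0$, the data $\tilde\theta(\epsilon)$ stay bounded and converge to $\theta^0$ in $L^2$. For these solutions $c(t)=\int F(-y)\theta^\epsilon(t,y)\,dy$, and $F\in L^2$, so the initial constants converge. Propositions \ref{Pdecay} and \ref{Pcompact}, applied to $\theta^\epsilon(\epsilon+\cdot)$, yield an inertial bounded solution $\theta_z$ with datum $\theta^0$. By Fatou's lemma,
\begin{equation}\label{asym}
\nm{\theta_z(t)-e^{-t\Lambda}\theta^0-\re(zW(t))}_2\le C_zt^{\sigma+1},\qquad0<t\le1.
\end{equation}
Comparing with \eqref{lower} as $j\to\infty$ shows that the $\theta_z$ are distinct, and that $\theta_z$ is not radial for $z\ne0$.

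The energy equality for $\theta^\epsilon$ gives $\theta_z\in L^\infty_tL^2\cap L^2_t\dot H^{1/2}$. It also gives weak $L^2$ convergence at each time. The formula for $c(t)$ therefore passes to the limit, which says that the velocity is $R^\perp\theta_z$.

Finally, multiply the equation by $a_R\theta_z$, integrate between two positive times, and let $R\to\infty$. The transport term vanishes in the limit, because $|R^\perp\theta_z|\,\theta_z^2$ is integrable. This gives the energy equality between those times, and \eqref{asym} extends it to \eqref{energy}. Continuity in $L^2$ follows from weak continuity and continuity of the norm.
\end{proof}

\begin{lemma}\label{Liter}
Let $\nu\ge\sigma$.
\begin{enumerate}[(a)]
\item We have $\re(zW)\in\E_\sigma$. If $f\in\E_\nu$, then $\mathcal If\in\E_{\nu+1}$ and $\PP\mathcal If=f$.
\item If $w,w'\in\E_\sigma$ and $w-w'\in\E_\nu$, then $\N(w)-\N(w')\in\E_\nu$.
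\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $\sigma'$ with $\sigma_*<\sigma'<\sigma+1$. On finitely many modes, scale invariance and the spectral radius formula give $\nm{S(t,t')}\le C(t/t')^{\sigma'}$. So the integral defining $\mathcal If$ converges, solves $\PP\mathcal If=f$, and has $L^2$ norm at most $Ct^{\nu+1}$. Also $\nm{W(t)}_2\le Ct^\sigma$.

For the derivatives, note that on finitely many modes $\PP-\partial_t-\Lambda$ is bounded on each $H^s$, $s\ge0$, uniformly for $\frac12\le t\le2$. Here we use \eqref{Omega} for $V$. Moreover, $e^{-t\Lambda}$ maps $H^s$ to $H^{s+1/2}$ with norm at most $Ct^{-1/2}$. Use Duhamel's formula $2k$ times on shrinking intervals, and rescale by a power of $\lambda$. The result is
\[
t^k\nm{\nabla^kw(t)}_2\le C\sup_{t/2\le t'\le t}\Big(\nm{w(t')}_2+\sum_{i\le k}t^{i+1}\nm{\nabla^i\PP w(t')}_2\Big).
\]
Applying this to $W$ and to $\mathcal If$ proves (a).

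(b) The map $\N$ is quadratic and commutes with rotations, so it preserves finiteness of the set of modes. Its linear terms map $\E_\nu$ into itself, because $\partial_\varphi$ is bounded on finitely many modes. For $w\in\E_\sigma$, the Sobolev inequality gives
\begin{equation}\label{sup}
\nm{\nabla^kw(t)}_\infty+\nm{\nabla^kR^\perp w(t)}_\infty\le C_kt^{\sigma-1-k}.
\end{equation}
By the Leibniz rule, the difference of the quadratic terms lies in $\E_{\nu+\sigma-2}\subset\E_\nu$.
\end{proof}

\section{Afterword}\label{S8}

\subsection{Sharpness}
The datum of Theorem \ref{T3} is smooth except at the origin. Thus the continuity assumption in Theorem \ref{T2} cannot be dropped at even one point. The datum also has gradient in $L^p$ for all $p<2$, and so lies in $H^s$ for all $s<1$. The exponent in the $H^1$ well-posedness theorem of \cite{DD} therefore cannot be lowered, even for bounded data.

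\subsection{Comparison with the Euler equations}
The renormalized law identifies the freedom at infinity in the same way for both equations. The difference lies at small scales. Bounded vorticity gives a log-Lipschitz velocity, whereas bounded temperature gives only $\nm{\nabla u(t)}_\infty\le C/t$. Uniform continuity improves this to $o(1/t)$, which is enough for uniqueness. Theorem \ref{T3} shows that a bound with large $C$ is not.

\subsection{What is not proved}
Proposition \ref{Pinst} is proved by contradiction and gives no numerical values for $A$ and $\beta$. The datum \eqref{datum} is invariant only under a discrete group of dilations. We do not know whether uniqueness can fail for the exactly homogeneous data of \cite{AB}.

\appendix
\section{Some lemmas}

\noindent For dyadic $N$, let $P_N$ be the Fourier multiplier with symbol $a_N$. Let $\nm f_*=\sup_{N\ge1}N^{-1/2}\nm{P_Nf}_\rho$.

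\begin{lemma}\label{Lcomm}
For $w\in L^\infty$ we have $\nm{\U[w]}_*\le C\nm w_*$. If $f$ is Lipschitz and $\nm g_\rho<\infty$, then
\[
\nm{\nabla[P_N,f]g}_\rho\le CN^{1/2}\nm{\nabla f}_\infty\nm g_*.
\]
\end{lemma}

\begin{proof}
Convolution with $N^2\phi(N\cdot)$, for $\phi$ rapidly decaying, is bounded in $\nm\cdot_\rho$ uniformly in $N\ge1$. Put $\Delta_{N'}=P_{N'}-P_{N'/2}$.

By \eqref{trunc}, $P_N\U[w]-\U[P_Nw]$ is the constant $\lim_R\big((a_RF)*(P_Nw-w)\big)(0)$. Each $\Delta_{N'}w$ is the divergence of a field whose $\rho$-norm is at most $C(N')^{-1/2}\nm w_*$. Since $|\nabla(a_RF)|\le C\rho$, summing over $N'>N$ bounds the constant by $C\nm w_*$. The first claim now follows from \eqref{Ubound}.

For the second, write $g=g'+\sum_{N'\ge16N}\Delta_{N'}g$ with $g'=P_{8N}g$. If $\phi_N$ is the kernel of $P_N$, then
\[
\nabla[P_N,f]g'(x)=\int\nabla\phi_N(x-y)\,(f(y)-f(x))\,g'(y)\,dy-\nabla f(x)\,P_Ng'(x).
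\]
This has norm at most $C\nm{\nabla f}_\infty\nm{g'}_\rho$. For $N'\ge16N$, the Fourier supports give
\[
[P_N,f]\Delta_{N'}g=P_N\big((f-P_{N'/16}f)\,\Delta_{N'}g\big).
\]
The gradient of this term has norm at most $CN(N')^{-1/2}\nm{\nabla f}_\infty\nm g_*$, and we sum over $N'$.
\end{proof}

\begin{lemma}\label{Ldet}
Let $Q$ be a contraction on a Hilbert space, let $B$ be Hilbert--Schmidt, and let $M=Q+B$. For $n\ge2$,
\[
\Big|T_n(Q,M)-\sum_{|\zeta|>4}\zeta^n\Big|\le n4^n\nm B_{HS}^2,
\]
where the sum is over eigenvalues of $M$, counted with algebraic multiplicity.
\end{lemma}

\begin{proof}
For $|z|<1$ let $Y(z)=z(1-zQ)^{-1}B$ and $D(z)=\det_2(1-Y(z))$. We use the standard properties of this regularized perturbation determinant \cite{GK,DHK}. It is analytic, and its zeros are the reciprocals of the eigenvalues of $M$ outside the closed unit disk, with multiplicity. It satisfies $\log|D|\le\frac12\nm Y_{HS}^2$. For small $z$, $\log D=-\sum_{k\ge2}\tr(Y^k)/k$.

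The coefficient of $z^n$ in $\tr(Y^k)$ is the sum of the traces of the words of length $n$ that contain $B$ exactly $k$ times and end in $B$. By cyclicity, this is $k/n$ times the sum over all words of length $n$ with $k$ letters $B$. Hence $\log D=-\sum_nT_nz^n/n$, with $T_1=0$.

Let $D_1(z)=D(z)\big/\prod_{|\zeta|>4}(1-\zeta z)$. On $|z|=\frac12$ we have $\nm Y_{HS}\le\nm B_{HS}$ and $|1-\zeta z|\ge1$. By the maximum principle, $\log|D_1|\le\frac12\nm B_{HS}^2$ for $|z|\le\frac12$. In $|z|<\frac14$ the function $D_1$ has no zeros, and $D_1(0)=1$. The Borel--Carath\'eodory inequality then bounds the $n$th Taylor coefficient of $\log D_1$ by $4^n\nm B_{HS}^2$. That coefficient is $-(T_n-\sum\zeta^n)/n$.
\end{proof}

\end{document}
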